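\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill \rule{2.3mm}{2.3mm}\medskip}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}

\title{\bf Homogenization and the spectrum of the $p$-Laplacian:\\ Bounded domains with uncountably many eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
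\noindent
We study the Dirichlet eigenvalue problem
$$
-\Div\big(|\nabla u|^{p-2}\nabla u\big)=\la|u|^{p-2}u \mbox{ in } \Omega .
$$
It is an old question whether its spectrum is discrete for every bounded domain $\Omega\subset\R^n$. We show that the answer is negative for all $n\ge2$ and all $1<p<2$: there is a perforated ball whose spectrum contains a Cantor set. No weight and no potential is involved, and the domain is connected.

The proof rests on a principle of Nefedov and Recke: near an approximate solution there are exact solutions as soon as the homogenized linearization is non-degenerate, even if the linearized operators do not converge in norm. We apply it to perturbations for which homogenization and linearization do not commute. Such a perturbation splits one eigenvalue into several, and the splitting can be repeated indefinitely.
\end{abstract}

\section{Introduction}

This paper is concerned with the eigenvalue problem
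\begin{equation}\label{EVP}
\left.
\begin{array}{l}
-\Delta_pu:=-\Div\big(|\nabla u|^{p-2}\nabla u\big)=\la|u|^{p-2}u \mbox{ in } \Omega,\\
u=0 \mbox{ on }\partial\Omega,
\end{array}
\right\}
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain, i.e. bounded, open and connected. Throughout we suppose that
\begin{equation}\label{ass}
n\ge2 \mb{} \quad\mbox{and}\quad 1<p<2 .
\end{equation}
The spectrum $\sigma_p(\Omega)$ is the set of all $\la\in\R$ for which \eqref{EVP} has a weak solution $u\in W_0^{1,p}(\Omega)\setminus\{0\}$. We write $B$ for the open unit ball in $\R^n$, and $\la_*$ for the eigenvalue in $B$ which belongs to the radial eigenfunction with exactly one nodal sphere. The main result is the following.

\begin{theorem}\label{main}
Suppose \eqref{ass}, and let $I$ be an open interval containing $\la_*$.

(i) There exist pairwise disjoint closed balls $D_1,D_2,\ldots\subset B$, which accumulate only on a compact set $E\subset B$ of $p$-capacity zero, such that
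$$
\Omega:=B\setminus\Big(E\cup\bigcup_{j}D_j\Big)
$$
is a domain and $\sigma_p(\Omega)\cap I$ contains a Cantor set. In particular, $\sigma_p(\Omega)$ is neither discrete nor countable.

(ii) For every $N$ one can remove finitely many disjoint closed balls from $B$ so that the resulting smooth domain has at least $N$ different eigenvalues in $I$.
\end{theorem}

\begin{remark}
The spectrum is discrete if $p=2$ or $n=1$. In general it is closed, its least element is simple and isolated \cite{An,Li90}, the second one is a minimax value \cite{AT}, and Lusternik--Schnirelman theory provides an unbounded sequence of eigenvalues \cite{GP}. For the questions whether the spectrum is discrete, and whether that sequence exhausts it, see e.g. \cite{Li08}. Countability theorems such as those in \cite{FNSS} require analytic functionals.

The closest results we know are the following. Binding and Rynne \cite{BR1,BR2} found non-variational eigenvalues, in any prescribed finite number, for periodic and Neumann problems with a potential. Bobkov \cite{Bo} obtained non-variational eigenvalues of \eqref{EVP} for $p$ close to $2$ on rectangles close to a square. Brasco and Franzina \cite{BF} constructed a non-discrete spectrum for a problem whose two sides have different homogeneities, on an open set with infinitely many components. That mechanism is not available for \eqref{EVP}. We are not aware of an earlier bounded domain for which $\sigma_p(\Omega)$ has a finite accumulation point.
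\end{remark}

\begin{remark}
The domain in (i) has infinitely many holes. We do not decide whether the spectrum is discrete for smooth domains, and we prove nothing for $p>2$.
\end{remark}

\begin{remark}
Our starting point is the method of Nefedov and Recke \cite{NR} for semilinear elliptic systems with oscillating coefficients (see also \cite{Re}). They construct exact solutions near approximate ones, and they get the necessary uniform invertibility, by a compactness argument, from the non-degeneracy of the homogenized linearization. In their setting the latter equals the linearization of the homogenized problem, and the outcome is local uniqueness.

We use the same scheme where these two operators differ. Add to \eqref{EVP} a potential of height $\ve^{1-p}$ in a layer of width $\ve$ around the nodal surface of an eigenfunction $u$. Its mass $\ve^{2-p}$ tends to zero, so it disappears from the limit of the nonlinear problems. In the linearized problem, however, it is multiplied by $|u|^{p-2}\approx\ve^{p-2}$ and survives as a surface term. This term can change the Morse index, and then new eigenfunctions must appear. Afterwards the potential is replaced by small holes, by means of the ``strange term'' of Cioranescu and Murat \cite{CM}.
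\end{remark}

The plan is as follows. Section \ref{sec2} contains two abstract results. Section \ref{sec3} contains the proof of Theorem \ref{main}. In Section \ref{sec4} we record a variant for the unperforated ball with a potential.

\section{Two abstract results of implicit function theorem type}\label{sec2}

Let $X$ be a separable reflexive Banach space, and let $\B(u,\rho)$ be its open ball with center $u$ and radius $\rho$. We write $\deg(T,\OO)$ for the Leray--Schauder degree of $\id-T$ on $\OO$ with respect to zero. This notation includes the assertion that $T$ has no fixed point on $\partial\OO$.

The first result takes the place of \cite[Theorem 2.1]{NR}. Our maps need not be $C^1$, so we use the degree instead of the contraction principle, in the classical way (cf. \cite{KZ}).

\begin{theorem}\label{ift}
Let $T_\ve:X\to X$ be continuous and compact, let $u,z\in X$ and $\al_\ve>0$, and let $L:X\to X$ be linear and compact with $\id-L$ injective. Suppose that
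\begin{equation}\label{lin}
\frac{T_{\ve_k}(u+\al_{\ve_k}v_k)-u}{\al_{\ve_k}}\to Lv+z\quad\mbox{whenever } \ve_k\to0 \mbox{ and } v_k\rightharpoonup v .
\end{equation}
Put $v_*:=(\id-L)^{-1}z$, take $R>\|v_*\|$, and let $i$ be the total algebraic multiplicity of the eigenvalues of $L$ in $(1,\infty)$. Then $\deg(T_\ve,\B(u,R\al_\ve))=(-1)^i$ for small $\ve$. Moreover, the fixed points of $T_\ve$ in this ball are, uniformly, of the form $u+\al_\ve v_*+o(\al_\ve)$.
\end{theorem}
{\bf Proof }
Let $\ve_k\to0$, $t_k\in[0,1]$, $\|v_k\|\le R$ and
$$
v_k=t_k\,\al_{\ve_k}^{-1}\big(T_{\ve_k}(u+\al_{\ve_k}v_k)-u\big)+(1-t_k)(Lv_k+z).
$$
If a subsequence converges weakly to $v$, then by \eqref{lin} it converges strongly to $Lv+z$. Hence $v_k\to v_*$. This gives the last assertion. It also shows that for small $\ve$ the homotopy has no fixed points with $\|v\|=R$. So the degree is that of $v\mapsto Lv+z$, which is $(-1)^i$.
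\qed

The second result is a version of the Sard--Smale theorem \cite{Sm} which needs only pointwise information.

\begin{lemma}\label{sard}
Let $\Sigma\subset X\times\R^l$, and let $\Pi$ be the projection onto $\R^l$. Suppose that for each $z\in\Sigma$ there is a subspace $N_z$ of dimension at most $l$ with
\begin{equation}\label{tang}
\dist(z'-z,N_z)=o(\|z'-z\|)\quad\mbox{for } \Sigma\ni z'\to z .
\end{equation}
Then $\{\Pi z:\ z\in\Sigma,\ \Pi N_z\ne\R^l\}$ has Lebesgue measure zero.
\end{lemma}
{\bf Proof }
Fix a countable dense set of bounded linear maps $\pi:X\times\R^l\to\R^l$. For each $z\in\Sigma$ one of them is injective on $N_z$. By \eqref{tang} there is then an integer $j$ with $\|z'-z\|\le j|\pi z'-\pi z|$ for all $z'\in\Sigma$ with $\|z'-z\|\le1/j$. Hence $\Sigma$ is a countable union of bounded pieces, on each of which some $\pi$ has a Lipschitz inverse.

Consider $g:=\Pi\circ\pi^{-1}$ for such a piece. If $z$ is in the piece and $\Pi N_z\ne\R^l$, then by \eqref{tang} the map $g$ sends the $\rho$-neighborhood of $\pi z$ into a set of diameter $O(\rho)$ lying within distance $o(\rho)$ of a hyperplane. This set has outer measure $o(\rho^l)$. The Vitali covering lemma gives the assertion.
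\qed

\section{Proof of Theorem \ref{main}}\label{sec3}

We write $\phi(t):=|t|^{p-2}t$, both for scalars and for vectors. We will use the following known facts.
\begin{itemize}
\item[(F1)] A bounded weak solution of $-\Delta_pw=f$ satisfies interior $C^{1,\gamma}$ estimates if $\int_{B_\rho(x)}|f|\le C\rho^{n-1+\delta}$ for all balls and some $\delta>0$ \cite{Lb93}. (Such an $f$ is locally the divergence of a H\"older field, so \cite{DKS} applies as well.) The estimates hold up to a smooth boundary on which $w=0$ and near which $f$ is bounded \cite{Lb88}.
\item[(F2)] Nonnegative solutions of $-\Delta_pw=V\phi(w)$ with bounded $V$ obey the strong maximum principle and Hopf's lemma \cite{Va}. Two positive solutions in $W_0^{1,p}$ of a bounded domain are proportional \cite{AH}.
\item[(F3)] A solution of a linear second order elliptic equation with smooth real coefficients in a domain is zero if it vanishes on a nonempty open subset \cite{Ar}.
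\item[(F4)] For positive continuous $V$ the problem $-(t^{n-1}\phi(y'))'=t^{n-1}V\phi(y)$, $y(0)=1$, $y'(0)=0$ has a unique global solution, which depends continuously on $V$ in $C^1_{\rm loc}$. For $V=1$ it has infinitely many zeros, all of them simple \cite{DM,RW}.
\end{itemize}

\subsection{The fixed point problem and its quadratic forms}

We call $(\Omega,q)$ \emph{admissible} if $\Omega$ is $B$ minus finitely many disjoint closed balls contained in $B$, and $0\le q\in C_c^\infty(\Omega)$. For such pairs we study
\begin{equation}\label{EVPq}
-\Delta_pu+q\phi(u)=\la\phi(u),\quad u\in W_0^{1,p}(\Omega).
\end{equation}
Functions are always extended by zero. We may assume that $I\subset(0,\Lambda)$ for some $\Lambda$. Fix
$$
r>\frac n{p-1},\qquad X:=L^r(B),\qquad \|f\|_*:=\sup\big\{\langle f,\psi\rangle:\ \psi\in C_c^\infty(\Omega),\ \|\nabla\psi\|_{r'}\le1\big\},
$$
and note that $1<r'<p$.

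Let $Sf\in W_0^{1,p}(\Omega)$ be the solution of $-\Delta_pw+q\phi(w)=f$. By Stampacchia's truncation argument, $S$ maps bounded subsets of $L^{r/(p-1)}(B)$ into bounded subsets of $W_0^{1,p}(B)\cap L^\infty(B)$, uniformly in $(\Omega,q)$. For $w\in X$ put
$$
\la(w):=\min\big\{\Lambda,\|S\phi(w)\|_p^{1-p}\big\},\qquad T(w)=T_{\Omega,q}(w):=S\big(\la(w)\phi(w)\big).
$$
The map $T:X\to X$ is continuous and compact. Its fixed points $u$ with $\la=\la(u)<\Lambda$ are exactly the solutions of \eqref{EVPq} with $\|u\|_p=1$ and $\la<\Lambda$. They belong to $C^1(\overline\Omega)$.

Such a fixed point is called \emph{regular} if $Z:=\{x\in\Omega:u(x)=0\}$ is a compact connected hypersurface and $\nabla u\ne0$ on $Z\cup\partial\Omega$. Then $\Omega^\pm:=\{\pm u>0\}$ are connected. For regular $u$ we put
$$
A:=D\phi(\nabla u),\qquad m:=\phi'(u)=(p-1)|u|^{p-2}.
$$
The eigenvalues of the matrix $A$ are $|\nabla u|^{p-2}$ and $(p-1)|\nabla u|^{p-2}$. So they have a positive lower bound. Moreover, $A\nabla u=(p-1)\phi(\nabla u)$.

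For small $|t|$ the level set $\{u=t\}$ consists of $C^1$ graphs over $Z$ and over components of $\partial\Omega$. The trace theorem and the coarea formula give, for $\psi\in W_0^{1,1}(\Omega)$ and $0\le\sigma<1$,
\begin{equation}\label{trace}
\int_{\{u=t\}}|\psi|\le C\|\nabla\psi\|_1,\qquad \int_\Omega|u|^{-\sigma}|\psi|\le C_\sigma\|\nabla\psi\|_1 .
\end{equation}
For $b\in C_c^\infty(\Omega)$, integration across the thin layer between $Z$ and $\{u=t\}$ gives
\begin{equation}\label{trace2}
\Big|\int_{\{u=t\}}\frac{b\psi}{|\nabla u|}-\int_Z\frac{b\psi}{|\nabla u|}\Big|\le o(1)\|\nabla\psi\|_{r'}\quad\mbox{for } t\to0 .
\end{equation}
Put $\theta:=1-n/r>2-p$. H\"older's inequality, \eqref{trace} and Sobolev's inequality yield
\begin{equation}\label{mv}
\int_\Omega m|v\psi|\le\Big(\int_\Omega m^{1/\theta}|\psi|\Big)^\theta\Big(\int_\Omega|v|^{r/n}|\psi|\Big)^{1-\theta}\le C\|v\|_r\|\nabla\psi\|_1 .
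\end{equation}

Let $H$ be the Hilbert space of all $v\in W_0^{1,2}(\Omega)$ with $\nabla v=0$ a.e. on $\{\nabla u=0\}$ and $\int A\nabla v\cdot\nabla v<\infty$, where the integral is taken over $\{\nabla u\ne0\}$. Such weighted spaces are customary for the linearized $p$-Laplacian, cf. \cite{Ta}. The space $H$ contains $u^+$, $u^-$ and all smooth functions supported near $Z$. It is compactly embedded into $L^2(Z)$ and, by \eqref{trace} with $\sigma>2-p$, into $L^2(m):=L^2(\Omega,m\,dx)$. For continuous $\beta\ge0$ on $Z$ we define
$$
a_\beta(v,\psi):=\int_\Omega\big(A\nabla v\cdot\nabla\psi+qmv\psi\big)+\int_Z\beta v\psi,\qquad
Q_\beta(v,\psi):=a_\beta(v,\psi)-\la\int_\Omega mv\psi .
$$
We write $Q_\beta(v):=Q_\beta(v,v)$ and denote the Morse index of $Q_\beta$ by $i_\beta$. We call $u$ \emph{non-degenerate} if $\ker Q_0=\R u$.

\begin{lemma}\label{forms}
(i) We have $u\in\ker Q_\beta$, $u^+\notin\ker Q_\beta$, and $Q_\beta=0$ on $\Span\{u^+,u^-\}$. In particular, $i_\beta\ge1$.

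(ii) If $v\in H$ vanishes on $Z$ and $Q_0(v)\le0$, then $v\in\Span\{u^+,u^-\}$.
\end{lemma}
{\bf Proof }
Integration by parts gives $Q_\beta(u^\pm,\psi)=-(p-1)\int_Z|\nabla u|^{p-1}\psi$, and this implies (i). For (ii) put $y:=u+\delta$ in $\Omega^+$ with $\delta>0$. Then
$$
A\nabla v\cdot\nabla v=y^2A\nabla(v/y)\cdot\nabla(v/y)+(p-1)\phi(\nabla u)\cdot\nabla(v^2/y).
$$
We integrate, use \eqref{EVPq}, let $\delta\to0$, and do the same in $\Omega^-$. Fatou's lemma gives $Q_0(v)\ge\int u^2A\nabla(v/u)\cdot\nabla(v/u)$. Hence $v/u$ is constant on $\Omega^+$ and on $\Omega^-$.
\qed

We also need the form without the potential,
$$
Q^\flat(v):=\int_\Omega\big(A\nabla v\cdot\nabla v-\la mv^2\big)\le Q_0(v).
$$
An open set $U\subset B$ is said to \emph{pin} $u$ if $U\cap Z\ne\emptyset$ and if $\{v\in H:\ v=0\mbox{ on }Z\cap U\}$ has no three-dimensional subspace on which $Q^\flat\le0$. All potentials and holes will be placed in pinning sets. Part (ii) of the next lemma will ensure that the final set $\Omega$ is open.

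\begin{lemma}\label{pin}
Let $U$ pin $u$.

(i) There is $0\le b\in C_c^\infty(U\cap\Omega)$ such that $i_\beta=1$ and $\ker Q_\beta=\R u$ whenever $\beta\ge b/|\nabla u|$.

(ii) The function $u$ is also pinned by open sets $U'$ with $\overline{U'}\subset U\cap\Omega$ whose closures have arbitrarily small $p$-capacity.
\end{lemma}
{\bf Proof }
(i) Take $0\le b_k\in C_c^\infty(U\cap\Omega)$ increasing to infinity on $U\cap\Omega$, and put $\beta_k:=b_k/|\nabla u|$. Suppose that each $Q_{\beta_k}$ is nonpositive on some three-dimensional space. Bases of these spaces which are orthonormal in $L^2(m)$ are bounded in $H$. Their weak limits are orthonormal, vanish on $Z\cap U$, and span a space on which $Q^\flat\le0$. This is impossible. So for some $k$ and all $\beta\ge\beta_k$ we have $i_\beta+\dim\ker Q_\beta\le2$, and Lemma \ref{forms}(i) gives the assertion.

(ii) Choose $t\in(p,2)$ and $\gamma$ with $\frac{n-1}{n-p}<\gamma<\frac{n-1}{n-t}$, and put $\rho:=\ve^\gamma<\ve$. Let $\{x_j\}$ be a maximal $\ve$-separated subset of $\{x\in Z\cap U:\dist(x,\partial U)>\ve\}$, and let $U_\ve:=\bigcup_jB_\rho(x_j)$. The $p$-capacity of $\overline{U_\ve}$ is $O(\ve^{1-n}\rho^{n-p})$, which tends to zero.

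Let $v\in H$ vanish on $Z\cap U_\ve$. We apply Poincar\'e's inequality on $B_\rho(x_j)$ and then on concentric balls of doubling radii. Since $t<n$, this bounds the modulus of the mean of $v$ over $B_{2\ve}(x_j)$ by $C\rho^{1-n/t}\|\nabla v\|_{L^t(B_{2\ve}(x_j))}$. The trace inequality on $B_{2\ve}(x_j)$ now gives
$$
\sum_j\int_{Z\cap B_{\ve}(x_j)}|v|^t\le C\ve^{n-1}\rho^{t-n}\int_\Omega|\nabla v|^t ,
$$
and $\ve^{n-1}\rho^{t-n}\to0$. Thus weak limits in $H$ of such functions, for $\ve\to0$, vanish on $Z\cap U$. The argument of (i) shows that $U_\ve$ pins $u$ for small $\ve$.
\qed

\subsection{Homogenization of the nonlinear problems}

We consider two types of approximation of $(\Omega,q)$ by admissible pairs $(\Omega_k,q_k)$.
\begin{itemize}
\item[(A)] $\Omega_k=\Omega$, $q_k\to q$ in $L^1$, and $q_k\le C(1+\dist(\cdot,Y)^{1-p})$ for some compact $C^1$ hypersurface $Y\subset\Omega$.
\item[(B)] $q_k=0$, and $\Omega_k$ is defined as follows. Let $\ve=\ve_k\to0$ and $R:=\ve/|\log\ve|$. Around each $x_j\in\ve\Z^n$ with $q(x_j)>0$ we remove from $\Omega$ the closed ball whose $p$-capacity relative to $B_R(x_j)$ equals $\ve^nq(x_j)$.
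\end{itemize}
Objects belonging to $(\Omega_k,q_k)$ carry the index $k$. Case (B) of the next lemma is known, cf. \cite{CM,DMM}. We include the short proof.

\begin{lemma}\label{hom}
In both cases $T_k\to T$ uniformly on bounded sets. Any bounded sequence of fixed points $u_k$ of $T_k$ has a subsequence which converges in $X$ to a fixed point $u$ of $T$, such that the eigenvalues converge and $\nabla u_k\to\nabla u$ a.e. The convergence holds in $C^1(\overline\Omega)$ in case (A), and in $C^1_{\rm loc}(\Omega\setminus\supp q)$ in case (B).
\end{lemma}
{\bf Proof }
We claim that the functionals $\int(|\nabla w|^p+q_k|w|^p)$ on $W_0^{1,p}(\Omega_k)$ $\Gamma$-converge in $L^p$ to $\int(|\nabla w|^p+q|w|^p)$ on $W_0^{1,p}(\Omega)$. In case (A) this follows from Fatou's lemma and the density of $C_c^\infty(\Omega)$.

In case (B) let $M_k$ be the union of the balls $B_R(x_j)$, so that $|M_k|\to0$. Let $\omega_k$ be the sum of the capacitary potentials of the holes in these balls. For $\psi\in C_c^\infty(\Omega)$ we have $\int|\psi\nabla\omega_k|^p\to\int q|\psi|^p$, so $(1-\omega_k)\psi$ is a recovery sequence. Conversely, let $W_0^{1,p}(\Omega_k)\ni w_k\rightharpoonup w$, and let $c_j$ be the mean of $w_k$ over $\partial B_R(x_j)$. Spherical averaging lowers the energy, hence
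$$
\int_{M_k}|\nabla w_k|^p\ge\sum_j\ve^nq(x_j)|c_j|^p .
$$
On the cube of side $\ve$ centered at $x_j$ we have $\int|w_k-c_j|^p\le C\ve^p|\log\ve|^n\int|\nabla w_k|^p$. So the sum tends to $\int q|w|^p$. Also $1_{\Omega\setminus M_k}\nabla w_k\rightharpoonup\nabla w$ in $L^p$. This proves the lower bound. It also shows that the last convergence is strong if the energies converge.

Now let $f_k\rightharpoonup f$ in $L^{r/(p-1)}$. By the claim and the uniform bounds, $S_kf_k\to Sf$ in $X$, and in case (B) the gradients converge in measure. Likewise $Sf_k\to Sf$. Hence $S_k\to S$, and therefore $T_k\to T$, uniformly on bounded sets. The $C^1$ convergence follows from (F1), because $\int_{B_\rho(x)}q_k\le C\rho^{n+1-p}$.
\qed

\begin{lemma}\label{lsc}
Let $u_k\to u$ be as in Lemma \ref{hom}, and let $u$ be regular. In case (B) suppose that $Z\cap\supp q=\emptyset$.

(i) For large $k$ the function $u_k$ is regular, and $Z_k\to Z$ in $C^1$.

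(ii) Let $v_k\in H_k$ satisfy $\int(A_k\nabla v_k\cdot\nabla v_k+m_kv_k^2)\le C$. Then a subsequence converges to some $v\in H$, weakly in $W_0^{1,p}(\Omega)$ and weakly in $W^{1,2}$ near $Z$, and
$$
m_k^{1/2}v_k\to m^{1/2}v\mbox{ in }L^2,\qquad Q^\flat(v)\le\liminf Q_k^\flat(v_k).
$$

(iii) If $U$ pins $u$, then $U$ pins $u_k$ for large $k$.
\end{lemma}
{\bf Proof }
(i) Case (A) is clear. In case (B) take a thin tubular neighborhood $N$ of $Z$. For large $k$ the zeros of $u_k$ in $\overline N$ form a graph $Z_k$ over $Z$ on which $\nabla u_k\ne0$, and $uu_k>0$ on $\partial N$. Let $w_k:=u_k$ on $\{x\notin N:uu_k<0\}$ and $w_k:=0$ elsewhere. Then $w_k\in W_0^{1,p}(\Omega_k)$ and $\|\nabla w_k\|_p^p=\la_k\|w_k\|_p^p$, while $|\{w_k\ne0\}|\to0$. So $w_k=0$ for large $k$, and (F2) gives (i).

(ii) By H\"older's inequality,
$$
\|\nabla v_k\|_p^2\le\|\nabla u_k\|_p^{2-p}\int|\nabla u_k|^{p-2}|\nabla v_k|^2\le C .
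$$
Moreover, $v_k$ is bounded in $W^{1,2}$ near $\overline N$, and in case (A) on all of $\Omega$. So we may assume weak and a.e. convergence to some $v$. Since $\nabla u_k\to\nabla u$ a.e., Egorov's theorem gives $v\in H$ and $\int A\nabla v\cdot\nabla v\le\liminf\int A_k\nabla v_k\cdot\nabla v_k$. It remains to show that $m_kv_k^2$ is equi-integrable. In $N$, and in case (A) everywhere, this follows from \eqref{trace} with $\sigma>2-p$, which holds there uniformly for $u_k$.

In case (B) multiply $v_k$ by a fixed cut-off function which vanishes near $Z$ and equals one outside $N$, and call the product $z$. Then $\int|\nabla u_k|^{p-2}|\nabla z|^2\le C$. We work in $\{u_k>0\}$; the other nodal domain is treated alike. Put $y:=u_k+\delta$. Testing $-\Delta_pu_k\ge0$ with $z^2/y$ gives
$$
\int|\nabla u_k|^py^{-2}z^2\le4\int|\nabla u_k|^{p-2}|\nabla z|^2 .
$$
For $t:=|\nabla u_k|/y$ we have $t\le1+t^p$ and $t^{2-p}\le1+t^p$. Therefore
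\begin{align*}
|\nabla(y^{p-2}z^2)|&\le(t+t^{2-p})y^{p-2}z^2+|\nabla u_k|^{p-2}|\nabla z|^2\\
&\le2y^{p-2}z^2+2|\nabla u_k|^py^{-2}z^2+|\nabla u_k|^{p-2}|\nabla z|^2 .
\end{align*}
So $y^{p-2}z^2$ is bounded in $W_0^{1,1}$, uniformly in $k$ and $\delta$. Letting $\delta\to0$, we find that $m_kz^2$ is bounded in $L^{n/(n-1)}$.

(iii) Otherwise we apply (ii) to orthonormal bases of three-dimensional spaces on which $Q_k^\flat\le0$, and to their linear combinations. The limits are orthonormal and vanish on $Z\cap U$. This contradicts the assumption.
\qed

Let $J\subset(0,\Lambda)$ be an open interval. A bounded open set $\OO\subset X$ is called a \emph{$J$-box} for $(\Omega,q,U)$ if $\deg(T_{\Omega,q},\OO)>0$ and if each fixed point in $\OO$ is regular, is pinned by $U$ and has its eigenvalue in $J$. We call $J$ \emph{good} for $(\Omega,q,U)$ if a $J$-box exists. Lemmas \ref{hom} and \ref{lsc} imply:

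\begin{corollary}\label{box}
A $J$-box for $(\Omega,q,U)$ is a $J$-box of the same degree for $(\Omega_k,q_k,U)$ if $k$ is large. In case (B) we assume here that the nodal surfaces of all fixed points in the box are disjoint from $\supp q$.
\end{corollary}

\subsection{Homogenization of the linearized problems}

Let $u$ be a regular fixed point of $T_{\Omega,q}$. Fix an even smooth function $\chi\ge0$, supported in $\{1\le|t|\le2\}$, with $\int\chi\phi'\,dt=1$. For $0\le b\in C_c^\infty(\Omega)$ put
$$
q^b_\ve:=\ve^{1-p}\,b\,\chi(u/\ve).
$$
For small $\ve$ this function is smooth, because $u$ is smooth where $u\ne0$ and $\nabla u\ne0$. As $\|q_\ve^b\|_1=O(\ve^{2-p})$, the potentials $q+q_\ve^b$ approximate $q$ in the sense of (A). The discrepancy of $u$ in the perturbed equation is $q_\ve^b\phi(u)=b\,(\chi\phi)(u/\ve)$. Since $\chi\phi$ is odd, the coarea formula and \eqref{trace2} give
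\begin{equation}\label{discr}
\|q_\ve^b\phi(u)\|_*=o(\ve).
\end{equation}
Let $G_\beta g\in H$ be defined by $a_\beta(G_\beta g,\cdot)=g$. Let $Pz:=z-u\int\phi(u)z$, which is the orthogonal projection in $L^2(m)$ onto $u^\perp$.

\begin{lemma}\label{linear}
Let $\ve_k\to0$ and $0<\al_k=o(\ve_k)$. Let $q_k=\tilde q_k+q^b_{\ve_k}$, where the admissible potentials $\tilde q_k$ are uniformly bounded and tend to $q$ in measure. Suppose that
$$
\|\al_k^{-1}(q_k-q)\phi(u)-f\|_*\to0\quad\mbox{and}\quad v_k\rightharpoonup v\mbox{ in }X .
$$
Then, with $\beta:=b/|\nabla u|$,
\begin{align}
\al_k^{-1}\big(T_k(u+\al_kv_k)-u\big)&\to PG_\beta(\la mv-f)\quad\mbox{in }X,\label{Tlin}\\
\al_k^{-1}\big(\la_k(u+\al_kv_k)-\la\big)&\to\langle f,u\rangle-\la\int muv,\label{lalin}
\end{align}
and the left-hand side of \eqref{Tlin} is bounded in $L^\infty$. (For $b=0$ the numbers $\ve_k$ play no role.)
\end{lemma}
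{\bf Proof }
Write $S_k(\la\phi(u+\al_kv_k))=u+\al_kz_k$. Subtracting \eqref{EVPq} we get
\begin{equation}\label{zk}
-\Div(\bar A_k\nabla z_k)+q_k\bar m_kz_k=g_k:=\la\hat m_kv_k-\al_k^{-1}(q_k-q)\phi(u).
\end{equation}
Here $\bar A_k$, $\bar m_k$ and $\hat m_k$ are the integrals over $t\in[0,1]$ of $D\phi(\nabla u+t\al_k\nabla z_k)$, $\phi'(u+t\al_kz_k)$ and $\phi'(u+t\al_kv_k)$. The integral $\int_0^1|\xi+t\eta|^{p-2}dt$ is comparable to $(|\xi|+|\eta|)^{p-2}$. Hence
$$
c\,(|\nabla u|+\al_k|\nabla z_k|)^{p-2}\le\bar A_k\le C|\nabla u|^{p-2},\qquad 0\le\bar m_k,\hat m_k\le Cm .
$$
In particular $\bar A_k\nabla z_k\cdot\nabla z_k\ge c|\nabla z_k|^p-C$, and $\|g_k\|_*\le C$ by \eqref{mv}.

Test \eqref{zk} with $(|z_k|-t)^+\,{\rm sign}\,z_k$, and put $E_t:=\{|z_k|>t\}$. The inequalities of H\"older and Young give
$$
\int_{E_t}|\nabla z_k|^p\le C|E_t|^{1-p'/r}\quad\mbox{for all }t\ge0 .
$$
Since $p'/r<p/n$, Stampacchia's lemma shows that $z_k$ is bounded in $W_0^{1,p}\cap L^\infty$. It follows that $\int\bar A_k\nabla z_k\cdot\nabla z_k\le C$.

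Along a subsequence $z_k\to z$ in $X$ and weakly in $W_0^{1,p}$. We may also assume that $\bar m_k,\hat m_k\to m$ a.e., and that $\bar A_k\to A$ a.e. on $\{\nabla u\ne0\}$. On the set $\{\nabla u=0\}$ the integral of $\al_k^{p-2}|\nabla z_k|^p$ is bounded, so $\nabla z=0$ there. On its complement $\bar A_k^{1/2}\nabla z_k\rightharpoonup A^{1/2}\nabla z$ in $L^2$. Thus $z\in H$.

Now test \eqref{zk} with a bounded $\psi\in H$. By dominated convergence $\bar A_k^{1/2}\nabla\psi\to A^{1/2}\nabla\psi$ in $L^2$. Because $m\in L^{r'}$, we also have $\hat m_k\psi\to m\psi$ and $\tilde q_k\bar m_k\psi\to qm\psi$ in $L^{r'}$. On the support of $q^b_{\ve_k}$ we have $\al_k|z_k|=o(|u|)$, hence $\bar m_k=(1+o(1))m$ uniformly. By the coarea formula and \eqref{trace2},
$$
\int q^b_{\ve_k}\bar m_kz_k\psi=\frac1{\ve_k}\int(\chi\phi')(u/\ve_k)\,b\,z_k\psi+o(1)\to\int_Z\beta z\psi .
$$
Bounded functions are dense in $H$. So $z=G_\beta(\la mv-f)$, and the whole sequence converges. Finally,
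$$
T_k(u+\al_kv_k)=\frac{u+\al_kz_k}{\|u+\al_kz_k\|_p},\qquad\la_k(u+\al_kv_k)=\la\|u+\al_kz_k\|_p^{1-p}.
$$
Expanding, and using $\la\int muz=a_\beta(z,u)=\la\int muv-\langle f,u\rangle$, we get \eqref{Tlin} and \eqref{lalin}.
\qed

\begin{corollary}\label{index}
(i) A non-degenerate regular fixed point is isolated and has index $(-1)^{i_0}$.

(ii) Let $\beta=b/|\nabla u|$ and $\ker Q_\beta=\R u$. Then there are $\al_\ve\to0$ such that, for small $\ve$,
$$
\deg\big(T_{\Omega,q+q^b_\ve},\B(u,\al_\ve)\big)=(-1)^{i_\beta}.
$$
\end{corollary}
{\bf Proof }
Put $Lv:=PG_\beta(\la mv)$. This operator is compact in $X$, by the truncation estimate used above. It is also compact and self-adjoint in $L^2(m)$, and $L^r(\Omega)$ is densely and continuously embedded into $L^2(m)$. Comparing kernels and cokernels of the Fredholm operators $\mu\,\id-L$ with $\mu\ne0$ in the two spaces, we see that the nonzero eigenvalues and their multiplicities are the same. Hence $\ker(\id-L)=\ker Q_\beta\cap u^\perp$, and $L$ has $i_\beta$ eigenvalues in $(1,\infty)$.

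Now we apply Theorem \ref{ift} and Lemma \ref{linear} with $f=0$. In (i) we take $T_\ve=T$ and arbitrary $\al_\ve\to0$. In (ii) we use \eqref{discr} to choose $\al_\ve=o(\ve)$ with $\|q^b_\ve\phi(u)\|_*=o(\al_\ve)$.
\qed

\begin{lemma}\label{generic}
Let finitely many boxes for $(\Omega,q,U)$ be given. Then there is $0\le h\in C_c^\infty(U\cap\Omega)$, with $\|h\|_\infty$ arbitrarily small, such that they are boxes of the same degrees for $(\Omega,q+h,U)$ and contain only non-degenerate fixed points.
\end{lemma}
{\bf Proof }
Take nonnegative $h_1,h_2,\ldots\in C_c^\infty(U\cap\Omega)$ whose span is dense in $C_0(U\cap\Omega)$. For $s\in\R^l$ write $s\cdot h:=\sum_{j\le l}s_jh_j$. By Corollary \ref{box} the boxes persist for $q+s\cdot h$ if $s_j\ge0$ and $\|s\cdot h\|_\infty$ is small. We claim that there are $l$ and $\delta>0$ such that, for all $s\in(0,\delta)^l$ and all fixed points $u$ of $T_{\Omega,q+s\cdot h}$ in the boxes, the map
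\begin{equation}\label{inj}
\K:=\ker Q_0\cap u^\perp\to\R^l,\qquad v\mapsto\Big(\int h_j\phi(u)v\Big)_{j\le l}
\end{equation}
is injective.

Otherwise for each large $l$ there are $s$ with $\|s\cdot h\|_\infty<1/l$, a fixed point $u_l$, and $v_l$ in the kernel of \eqref{inj} with $\int m_lv_l^2=1$. By Lemma \ref{forms}(i), $Q_l^\flat\le0$ on $\Span\{u_l^+,u_l^-,v_l\}$. By Lemmas \ref{hom} and \ref{lsc} we get limits $u$ and $v\ne0$ such that $u$ is pinned by $U$, $v=0$ in $U\cap\Omega$, and $Q^\flat\le0$ on $\Span\{u^+,u^-,v\}$. This space has dimension three because $U$ meets $Z$. This contradiction proves the claim.

Let $\Sigma$ be the set of the pairs $(u,s)$ from the claim. By Lemma \ref{linear}, condition \eqref{tang} holds with
$$
N_{(u,s)}:=\big\{(v,\sigma):\ v=PG_0\big(\la mv-(\sigma\cdot h)\phi(u)\big)\big\}.
$$
Testing with elements of $\K$ shows that here $\sigma$ is orthogonal to the image of \eqref{inj}. If $\sigma=0$, then $v\in\K$. Hence $\dim\Pi N_{(u,s)}\le l-\dim\K$ and $\dim N_{(u,s)}\le l$. By Lemma \ref{sard}, for almost all $s$ every fixed point in the boxes has $\K=\{0\}$.
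\qed

\subsection{Construction and splitting of good intervals}

\begin{lemma}\label{start}
The interval $I$ is good for $(B,q,B)$ with some admissible $q$.
\end{lemma}
{\bf Proof }
Use (F4) with $V=1-\kappa\zeta$. Here $\zeta\ge0$ is smooth and nonincreasing, equals one near zero, and is supported well before the first zero of the solution for $\kappa=0$. Rescale so that the second zero lies at radius one. For small $\kappa\ge0$ this gives a regular radial fixed point $u$ for a radial nonincreasing potential $q=O(\kappa)$, with eigenvalue $\la\in I$. For $\kappa=0$ it is pinned by $B$, by Lemma \ref{forms}(ii). By Lemma \ref{lsc}(iii) the same holds for some small $\kappa>0$, which we fix.

Next we show that $i_0\ge2$. Let $R\in(0,1)$ be the first positive critical radius of $u$, and put $v_1:=1_{\{|x|<R\}}\partial_{x_1}u$. By the radial equation $\phi(\nabla u)$ is Lipschitz, and so is $\nabla u$, since $\phi^{-1}\in C^1$. Hence $v_1$ is Lipschitz, $A\nabla v_1=1_{\{|x|<R\}}\partial_{x_1}\phi(\nabla u)$ is bounded, and $v_1\in H$. We differentiate \eqref{EVPq} and test with $v_1$. This gives
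$$
Q_0(v_1)=-\int\phi(u)\,\partial_{x_1}q\,\partial_{x_1}u<0 .
$$
By the proof of Lemma \ref{forms}(i), $Q_0$ is also negative at a radial function near $u^+$. That function is $Q_0$-orthogonal to $v_1$ by parity. So $i_0\ge2$.

Let $\mu_1(\beta)\le\mu_2(\beta)\le\ldots$ be the eigenvalues of $a_\beta$ on $u^\perp\subset L^2(m)$. We know that $\mu_1(\beta)<\la$ for all $\beta$ and that $\mu_2(0)<\la$. By Lemma \ref{pin}(i), $\mu_2(\beta)>\la$ for large constants $\beta$. So $\mu_2(\beta_0)=\la$ for some constant $\beta_0>0$. By Lemma \ref{forms} the trace on $Z$ is injective on $\K:=\ker Q_{\beta_0}\cap u^\perp$.

Choose a common Lebesgue point $x_0\in Z$ of these traces at which they do not all vanish. For small $\eta>0$ the form $\eta\int_Zv^2-v(x_0)^2$ on $\K$ is non-degenerate with exactly one negative eigenvalue. Smoothing the point mass, we obtain a smooth function $\beta_1$ on the sphere $Z$ such that $\int_Z\beta_1v^2$ has the same property. By first order perturbation theory, $\beta:=\beta_0+t\beta_1>0$ satisfies $\mu_2(\beta)<\la<\mu_3(\beta)$ for small $t>0$. Thus $i_\beta=2$ and $\ker Q_\beta=\R u$.

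Take $0\le b\in C_c^\infty(B)$ with $b=\beta|\nabla u|$ on $Z$. By Corollary \ref{index}(ii) and Lemma \ref{lsc}, the ball $\B(u,\al_\ve)$ is an $I$-box for $(B,q+q^b_\ve,B)$ if $\ve$ is small.
\qed

\begin{lemma}\label{split}
Let $J_1,\ldots,J_N$ be good for $(\Omega,q,U)$, and let $\eta>0$. Then there are $0\le h\in C_c^\infty(U\cap\Omega)$ and open intervals $J',J''$ of length less than $\eta$, with disjoint closures contained in $J_1$, such that $J',J'',J_2,\ldots,J_N$ are good for $(\Omega,q+h,U)$.
\end{lemma}
{\bf Proof }
We increase the potential several times inside $U\cap\Omega$ and keep the name $q$ for it. Each change is taken so small that the boxes already present persist (Corollary \ref{box}).

By Lemma \ref{generic} and Corollary \ref{index}(i) we may assume that the $J_1$-box contains a non-degenerate fixed point $u$ of index $+1$. Let $\OO\not\ni0$ be a small ball around $u$ inside the box, so that $\OO$ has degree $+1$. Take $b$ from Lemma \ref{pin}(i) and add $q^b_\ve$ to the potential. For small $\ve$ the degree on $\OO$ is still $+1$. But by Corollary \ref{index}(ii) the degree on $\B(u,\al_\ve)$ is $-1$. Hence
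$$
\OO\setminus\overline{\B(u,\al_\ve)}\ \mbox{ is a $J_1$-box of degree }2 .
$$
After another application of Lemma \ref{generic} this box contains two different non-degenerate fixed points $u_1,u_2$ of index $+1$. As $\OO$ is convex, $u_2\ne-u_1$. If their eigenvalues differ, small balls around $u_1$ and $u_2$ are the required boxes.

Suppose that both have the eigenvalue $\la$. We claim that $|u_1|\not\equiv|u_2|$ in $U\cap\Omega$. Otherwise, since both are $C^1$, we have $u_1=w$ near a point of $Z_1\cap U$, where $w=u_2$ or $w=-u_2$. Let $N^\pm$ be the two sides of a thin tubular neighborhood of $Z_1$. Near any point of $N^\pm$ in the closure of the interior of $\{u_1=w\}$, both functions and both gradients are nonzero. So there $u_1-w$ solves a linear elliptic equation with smooth coefficients. By (F3) and connectedness, $u_1=w$ in $N^\pm$. Hence $Z_1=Z_2$, and (F2) gives $u_1=w$ in $\Omega$, a contradiction.

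So there is $0\le h\in C_c^\infty(U\cap\Omega)$ with $\int h|u_1|^p\ne\int h|u_2|^p$. Apply Theorem \ref{ift} and Lemma \ref{linear} at $u_j$, with the potentials $q+\ve h$, with $\al_\ve=\ve$, $b=0$ and $f=h\phi(u_j)$. For large $R$ and small $\ve$ the balls $\B(u_j,R\ve)$ have degree $+1$. Since $v_*\in u_j^\perp$, it follows from \eqref{lalin} that the eigenvalues of all fixed points in them are
$$
\la+\ve\int h|u_j|^p+o(\ve),\qquad j=1,2 .
$$
This yields $J'$ and $J''$.
\qed

\subsection{Replacement of the potential by holes}

\begin{lemma}\label{holes}
Let $J_1,\ldots,J_N$ be good for $(\Omega,q,U)$, let $\supp q\subset U$, and let $\eta>0$. Then these intervals are good for some $(\Omega',0,U')$ with the following properties. The domain $\Omega'$ is $\Omega$ minus finitely many disjoint closed balls contained in $U\cap\Omega$. The set $\overline{U'}$ lies in $U\cap\Omega$ and has $p$-capacity less than $\eta$.
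\end{lemma}
{\bf Proof }
By Lemma \ref{generic} we may assume that each $J_i$ contains the eigenvalue of a non-degenerate fixed point $u_i$ of index $+1$ which is pinned by $U$. Applying Lemma \ref{pin}(ii) to each $u_i$ and taking the union, we find a set $U'$ as required which pins all of them.

Before we can perforate, we have to remove the potential from a neighborhood of $Y:=Z_1\cup\ldots\cup Z_N$. Let $0\le\zeta_\ve\le1$ be smooth, equal to zero where $\dist(\cdot,Y)\le\ve$ and to one where $\dist(\cdot,Y)\ge2\ve$. Let $\varrho_j(x)=\varrho(x/(M\ve)-j)$, $j\in\Z^n$, be a smooth partition of unity with compact supports. If the constant $M$ is large, then
$$
c_j:=\frac{\int\varrho_j}{\int\zeta_\ve\varrho_j}\in[1,2]\quad\mbox{for all $j$ and all small $\ve$.}
$$
Put $q_\ve:=q\,\zeta_\ve\sum_jc_j\varrho_j$. Then $q_\ve-q=q\sum_jg_j$ with $g_j:=(c_j\zeta_\ve-1)\varrho_j$. The functions $g_j$ are bounded and have mean zero. Their supports have diameter $O(\ve)$, overlap boundedly, and lie in a $C\ve$-neighborhood $Y_\ve$ of $Y$. The function $q\phi(u_i)$ is H\"older continuous with exponent $p-1$. So Poincar\'e's inequality and the trace theorem give
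$$
\Big|\int(q_\ve-q)\phi(u_i)\psi\Big|\le C\ve\int_{Y_\ve}|\nabla\psi|+C\ve^{p-1}\int_{Y_\ve}|\psi|\le C\big(\ve^{1+1/r}+\ve^p\big)\|\nabla\psi\|_{r'} .
$$

Choose $\al_\ve=o(\ve)$ with $\ve^{1+1/r}+\ve^p=o(\al_\ve)$. By Theorem \ref{ift} and Lemmas \ref{linear} and \ref{lsc}, the ball $\B(u_i,\al_\ve)$ is a $J_i$-box for $(\Omega,q_\ve,U')$ if $\ve$ is small. Moreover, all fixed points $w$ in it are $C^1$-close to $u_i$ and satisfy $\|w-u_i\|_\infty=O(\al_\ve)$. Hence their nodal surfaces lie within distance $o(\ve)$ of $Z_i$ and do not meet $\supp q_\ve$. We fix such an $\ve$ and apply case (B) of Corollary \ref{box} to $(\Omega,q_\ve)$.
\qed

\subsection{Passage to infinitely many holes}

Start with Lemma \ref{start} and $\Omega_0=U_0=B$. In the $k$-th step apply Lemma \ref{split} to an interval which has been present longest, and then apply Lemma \ref{holes}, both with $\eta=1/k$. We obtain admissible domains $\Omega_k$ and nonempty open sets $U_k$ with
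$$
\Omega_k\subset\Omega_{k-1},\qquad\Omega_{k-1}\setminus\Omega_k\subset U_{k-1},\qquad\overline{U_k}\subset U_{k-1}\cap\Omega_{k-1},\qquad{\rm cap}_p\,\overline{U_k}<1/k .
$$
We also obtain $k+1$ disjoint subintervals of $I$ which are good for $(\Omega_k,0,U_k)$. Each of them meets $\sigma_p(\Omega_k)$. This proves assertion (ii).

Every interval is split at some step, so the intervals form a binary tree. The intersections along its branches form a Cantor set $\mathcal C\subset I$. Each $\la\in\mathcal C$ is a limit of numbers $\la_k\in\sigma_p(\Omega_k)$.

Let $D_1,D_2,\ldots$ be the removed balls, and put
$$
E:=\bigcap_{k\ge1}\overline{U_k},\qquad\Omega:=\bigcap_k\Omega_k\setminus E=\bigcup_k\big(\Omega_k\setminus\overline{U_k}\big).
$$
Then $\Omega$ is open. The compact set $E$ has $p$-capacity zero and meets no $D_j$, and each neighborhood of $E$ contains all but finitely many $D_j$. The Hausdorff dimension of $E$ is at most $n-p<n-1$. So the segment between two given points of $\Omega$ misses $E$ after an arbitrarily small translation. It then meets only finitely many $D_j$, and each of these is surrounded by a spherical shell contained in $\Omega$. Hence $\Omega$ is connected.

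Finally, let $\la\in\mathcal C$, and let $u_k$ be normalized eigenfunctions in $\Omega_k$ with eigenvalues $\la_k\to\la$. They are bounded in $W_0^{1,p}(B)\cap L^\infty(B)$. A subsequence converges weakly to a bounded function $u$ with $\|u\|_p=1$, which belongs to $W_0^{1,p}(\Omega_k)$ for all $k$. Testing with $u_k-u$ gives
$$
\int\phi(\nabla u_k)\cdot\nabla(u_k-u)\to0 .
$$
So the convergence is strong, and $-\Delta_pu=\la\phi(u)$ in $\Omega$. Choose smooth functions $0\le\zeta_k\le1$, equal to one near $\overline{U_k}$, with $\zeta_k\to0$ in $W^{1,p}(B)$. Then $(1-\zeta_k)u\in W_0^{1,p}(\Omega_k\setminus\overline{U_k})$ and $(1-\zeta_k)u\to u$ in $W^{1,p}$. Hence $u\in W_0^{1,p}(\Omega)$ and $\la\in\sigma_p(\Omega)$. Theorem \ref{main} is proved.
\qed

\section{The ball with a potential}\label{sec4}

If the potentials are not converted into holes, the construction gives a result on a fixed smooth domain.

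\begin{theorem}
Suppose \eqref{ass}, let $1\le\tau<1/(p-1)$, and let $I$ be an open interval containing $\la_*$. Then there are $0\le q\in L^\tau(B)$ of arbitrarily small norm and a Cantor set $\mathcal C\subset I$ such that
$$
-\Delta_pu+q|u|^{p-2}u=\la|u|^{p-2}u\mbox{ in }B
$$
has a nontrivial distributional solution $u\in W_0^{1,p}(B)\cap L^\infty(B)$ for every $\la\in\mathcal C$.
\end{theorem}
{\bf Proof }
We have $\|q^b_\ve\|_\tau^\tau=O(\ve^{1-\tau(p-1)})$. All other potentials used in Lemmas \ref{start} and \ref{split} can be taken uniformly small. So we can iterate Lemma \ref{split} with $\Omega=U=B$ in such a way that the potentials $q_k$ converge in $L^\tau$ to a small limit $q$. The Cantor set and the eigenfunctions $u_k\rightharpoonup u$ are obtained as before. The $u_k$ are uniformly bounded and converge in measure, so $\int q_k\phi(u_k)(u_k-u)\to0$. Hence $u_k\to u$ strongly in $W_0^{1,p}(B)$, and $u$ solves the equation.
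\qed

\begin{thebibliography}{99}
\bibitem{AH} W. Allegretto, Y.X. Huang, A Picone's identity for the $p$-Laplacian and applications. Nonlinear Anal. 32 (1998).
\bibitem{An} A. Anane, Simplicit\'e et isolation de la premi\`ere valeur propre du $p$-laplacien avec poids. C. R. Acad. Sci. Paris S\'er. I 305 (1987).
\bibitem{AT} A. Anane, N. Tsouli, On the second eigenvalue of the $p$-Laplacian. Pitman Res. Notes Math. Ser. 343 (1996).
\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. J. Math. Pures Appl. 36 (1957).
\bibitem{BR1} P.A. Binding, B.P. Rynne, The spectrum of the periodic $p$-Laplacian. J. Differential Equations 235 (2007).
\bibitem{BR2} P.A. Binding, B.P. Rynne, Variational and non-variational eigenvalues of the $p$-Laplacian. J. Differential Equations 244 (2008).
\bibitem{Bo} V. Bobkov, Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist. Preprint, 2026 (quoted from memory).
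\bibitem{BF} L. Brasco, G. Franzina, A pathological example in nonlinear spectral theory. Adv. Nonlinear Anal. 8 (2019).
\bibitem{CM} D. Cioranescu, F. Murat, Un terme \'etrange venu d'ailleurs. Coll\`ege de France Seminar, Vol. II, Pitman, 1982.
\bibitem{DMM} G. Dal Maso, F. Murat, Asymptotic behaviour and correctors for Dirichlet problems in perforated domains with homogeneous monotone operators. Ann. Scuola Norm. Sup. Pisa 24 (1997).
\bibitem{DM} M. del Pino, R. Man\'asevich, Global bifurcation from the eigenvalues of the $p$-Laplacian. J. Differential Equations 92 (1991).
\bibitem{DKS} L. Diening, P. Kaplick\'y, S. Schwarzacher, BMO estimates for the $p$-Laplacian. Nonlinear Anal. 75 (2012).
\bibitem{FNSS} S. Fu\v{c}\'{\i}k, J. Ne\v{c}as, J. Sou\v{c}ek, V. Sou\v{c}ek, Spectral Analysis of Nonlinear Operators. Lecture Notes in Math. 346, Springer, 1973.
\bibitem{GP} J.P. Garc\'{\i}a Azorero, I. Peral Alonso, Existence and nonuniqueness for the $p$-Laplacian: nonlinear eigenvalues. Comm. Partial Differential Equations 12 (1987).
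\bibitem{KZ} M.A. Krasnosel'skii, P.P. Zabreiko, Geometrical Methods of Nonlinear Analysis. Springer, 1984.
\bibitem{Lb88} G.M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations. Nonlinear Anal. 12 (1988).
\bibitem{Lb93} G.M. Lieberman, Sharp forms of estimates for subsolutions and supersolutions of quasilinear elliptic equations involving measures. Comm. Partial Differential Equations 18 (1993).
\bibitem{Li90} P. Lindqvist, On the equation $\Div(|\nabla u|^{p-2}\nabla u)+\la|u|^{p-2}u=0$. Proc. Amer. Math. Soc. 109 (1990).
\bibitem{Li08} P. Lindqvist, A nonlinear eigenvalue problem. In: Topics in Mathematical Analysis, World Scientific, 2008.
\bibitem{NR} N.N. Nefedov, L. Recke, A common approach to singular perturbation and homogenization II: Semilinear elliptic systems. arXiv preprint, 2023.
\bibitem{Re} L. Recke, An H-convergence-based implicit function theorem for homogenization of nonlinear non-smooth elliptic systems. arXiv:2605.11976.
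\bibitem{RW} W. Reichel, W. Walter, Sturm--Liouville type problems for the $p$-Laplacian under asymptotic non-resonance conditions. J. Differential Equations 156 (1999).
\bibitem{Sm} S. Smale, An infinite dimensional version of Sard's theorem. Amer. J. Math. 87 (1965).
\bibitem{Ta} P. Tak\'a\v{c}, On the Fredholm alternative for the $p$-Laplacian at the first eigenvalue. Indiana Univ. Math. J. 51 (2002).
\bibitem{Va} J.L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations. Appl. Math. Optim. 12 (1984).
\end{thebibliography}

\end{document}
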